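\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\id}{id}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Absence of Cremer points]{Absence of Cremer points for uniformly quasiregular maps in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suppose that $f$ is a uniformly quasiregular map in dimension $n\geq3$, and that $x_0$ is a fixed point of $f$ which is neither attracting nor repelling. We show that either $x_0$ has arbitrarily small invariant neighborhoods, or $x_0$ attracts an open set of density one at $x_0$. Hence, the Cremer points of planar dynamics have no higher dimensional counterpart. As a consequence, the iterates converge to a single boundary point in every parabolic basin, which settles a problem left open by Hinkkanen, Martin and Mayer.
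\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a connected oriented Riemannian $n$-manifold. A continuous map $f\colon M\to M$ of class $W^{1,n}_\loc$ is \emph{$K$-quasiregular} if $|Df|^n\leq KJ_f$ almost everywhere, and \emph{uniformly quasiregular} if one $K$ works for all iterates $f^j$. The \emph{Fatou set} of such a map is the largest open set where the iterates form a normal family, and the \emph{Julia set} is its complement. A Fatou component $U$ with $f(U)\subset U$ is a \emph{rotation domain} if $f^{j_k}\to\id$ locally uniformly in $U$ for some $j_k\to\infty$.

A fixed point $x_0$ is \emph{attracting} if $f^j\to x_0$ uniformly near $x_0$. It is \emph{repelling} if it is attracting for a local inverse of $f$, and \emph{neutral} if it is neither attracting nor repelling. Hinkkanen, Martin and Mayer \cite{HMM} developed the local theory of fixed points, constructed neutral examples, and proved the following version of Fatou's classification.

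\begin{thm}[{\cite[Proposition 4.9]{HMM}}]\label{thm:HMM}
Let $f\colon\S^n\to\S^n$ be uniformly quasiregular of degree at least two, and let $U$ be a Fatou component with $f(U)\subset U$. Then $U$ is an attracting basin, or $U$ is a rotation domain, or some subsequence of the iterates converges in $U$ to a fixed point on $\partial U$.
\end{thm}

The dynamics near a general neutral fixed point has remained undetermined. In the plane there are three possibilities: Siegel points, parabolic points, and \emph{Cremer points}. A Cremer point is a neutral fixed point which lies in the Julia set but attracts no open set. Such points arise from small divisors, and the origin is one for $e^{2\pi i\alpha}z+z^2$ for a residual set of $\alpha\in\R$; see \cite{Milnor}. Our main result is that they do not exist when $n\geq3$.

\begin{thm}\label{thm:main}
Let $n\geq3$, and let $x_0$ be a neutral fixed point of a uniformly quasiregular map $f\colon M\to M$. Then exactly one of the following holds.
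\begin{itemize}
\item \emph{(Siegel point)} There are arbitrarily small open neighborhoods of $x_0$ which $f$ maps homeomorphically onto themselves.
\item \emph{(Parabolic point)} The point $x_0$ lies in the Julia set and is an isolated fixed point. There is an open set of Lebesgue density one at $x_0$ on which $f^j\to x_0$ locally uniformly, and the same is true for the local inverse of $f$.
\end{itemize}
\end{thm}

There is no smoothness assumption and no arithmetic condition. The theorem is local, as the proof uses only the germ of $f$ at $x_0$.

Hinkkanen, Martin and Mayer point out that they do not prove the uniqueness of the boundary fixed point in Theorem \ref{thm:HMM}. Fletcher \cite[Theorem 1.4]{Fletcher} recently proved uniqueness when $U$ is a uniform domain with uniformly perfect boundary. Our second result removes all assumptions on $U$.

\begin{thm}\label{thm:fatou}
Let $n\geq3$, let $M$ be closed, and let $f\colon M\to M$ be non-constant and uniformly quasiregular. Then the Julia set contains only finitely many fixed points. Moreover, if $U$ is a Fatou component with $f(U)\subset U$ and $U$ is not a rotation domain, then the full sequence $(f^j)$ converges locally uniformly in $U$, either to an attracting fixed point in $U$ or to a parabolic fixed point on $\partial U$.
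\end{thm}

Hinkkanen has asked whether a non-injective uniformly quasiregular map can have a nondegenerate continuum of fixed points; see \cite{FM}. By Theorem \ref{thm:fatou}, such a continuum cannot meet the Julia set, and must lie in a rotation domain. We do not decide whether non-injective maps of closed manifolds can have rotation domains when $n\geq3$.

Our argument has a parallel in Kangasniemi's extension \cite{Kangasniemi} of Martio's obstruction for periodic quasiregular maps to groups of screw motions. He handles the irrational rotations by counting the group elements up to each scale and discarding a small set for each of them, with a small power to spare. In high enough codimension, a modulus estimate then converges \cite[Sections 8--9]{Kangasniemi}. After an inversion, a parabolic M\"obius map is a screw motion, and a neutral fixed point may be viewed as a rough version of one. We apply a loosely similar count to a rough flow, and find that for $n\geq3$ the points which escape to infinity form a removable set. This is the only step where $n\geq3$ is needed. We then control the rotational part by conjugating with dilations, in the spirit of \cite[Theorem 1.5]{Kangasniemi}.

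\subsection{Structure of this paper}
Section \ref{sect:groups} collects facts on compact groups of quasiconformal maps. In Section \ref{sect:flows} we prove the removability theorem, and in Section \ref{sect:harnack} we derive from it a Harnack inequality for escape times. In Section \ref{sect:limits} we blow up a neutral fixed point which is not a Siegel point, and obtain a compact group together with a flow. Section \ref{sect:dimension} shows that the flow is parabolic. Theorems \ref{thm:main} and \ref{thm:fatou} are proven in Sections \ref{sect:main} and \ref{sect:fatou}.

\section{Groups of quasiconformal maps}\label{sect:groups}

We fix $n\geq3$ and $K\geq1$, and allow all constants to depend on them. We write $\S^n=\R^n\cup\{\infty\}$ and $B(r)=B(0,r)$. If $B$ is a ball, then $\lambda B$ is the concentric ball with $\lambda$ times the radius. An embedding of an open set is \emph{$K$-quasiconformal} if both it and its inverse are $K$-quasiregular.

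We use the standard normality and convergence theorems for these maps without comment; see \cite{IM,Rickman,Vaisala}. We also fix two standard constants. There is $\Lambda\geq2$ such that every $K$-quasiconformal $g\colon B(2r)\to\R^n$ with $g(0)=0$ satisfies
\begin{equation}\label{eq:qs}
\max_{|x|=r}|g(x)|\leq\Lambda\min_{|x|=r}|g(x)|.
\end{equation}
By Gehring's theorem, there is $p>n$ such that locally bounded families of $K$-quasiconformal maps are bounded in $W^{1,p}_\loc$.

\begin{thm}[Martin \cite{Martin}, Newman \cite{Newman}]\label{thm:Lie}
A compact group acting effectively by quasiconformal homeomorphisms on a domain of $\S^n$ is a Lie group. Each of its elements other than the identity has a nowhere dense fixed set.
\end{thm}

\subsection{Escape times}
An embedding $g\colon U\to\R^n$ of an open set $U\subset\R^n$ is \emph{uniformly $K$-quasiconformal} if each $g^j$, $j\in\Z$, is $K$-quasiconformal on the open set where it is defined. Let $\eta=1/100$. For a ball $B$ of radius $r$, the \emph{escape time} $T_g(B)$ is the least $j\geq1$ for which $g^j$ is undefined at some point of $B$ or moves some point of $B$ by more than $\eta r$. If there is no such $j$, then $T_g(B)=\infty$. This is modeled on the escape norms used in Hilbert's fifth problem.

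\begin{lemma}\label{lem:newman}
For every $\delta>0$ there is an integer $\mu(\delta)\geq1$ with the following property. If $g$ is uniformly $K$-quasiconformal, $B$ has radius $r$, and $T_g(B)>\mu(\delta)$, then $|g-\id|\leq\delta r$ on $\frac12B$. If in addition $g$ extends to a homeomorphism of $\S^n$ with $K$-quasiconformal iterates, then the extension satisfies the same bound on $5B$.
\end{lemma}

\begin{proof}
Let $B=B(1)$ and $T_{g_k}(B)\to\infty$, and let $g$ be a subsequential limit of $(g_k)$ on $B$. For the first claim it suffices to show that $g=\id$ on $B(1/2)$.

The positive iterates of $g$ are defined and $K$-quasiconformal on $B(0.9)$, and move its points by at most $\eta$. We use recurrence as in \cite[Lemma 2.1]{Kangasniemi}. Choose $j_k$ with $l_k=j_{k+1}-j_k\to\infty$ so that $g^{j_k}\to\gamma$ and $g^{l_k}\to\gamma'$. Then $\gamma\circ\gamma'=\gamma$ on $B(0.8)$. Since $\gamma$ is injective, $\gamma'=\id$ there.

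Let $X$ be the closure of $\bigcup_{j\geq0}g^j(B(1/2))$. The uniform closure $G$ of the maps $g^j|X$, $j\geq0$, is a compact semigroup. It is a group, since a limit of $g^{l_k-1}$ inverts $g$. It acts effectively on the interior $W$ of $X$, which is connected. Hence, $G$ is a Lie group.

If $G$ is nontrivial, it contains an element $\sigma$ of prime order $l$. We apply the degree argument of \cite{Dress}. The map $\psi=l^{-1}\sum_{i=1}^l\sigma^i\colon W\to\R^n$ is $\sigma$-invariant and within $\eta$ of the identity. Choose $y\in B(1/4)$ with $\sigma(y)\neq y$. The degree of $\psi$ over $y$ is one. However, the compact set $\psi^{-1}\{y\}$ contains no fixed point of $\sigma$, so near this set $\psi$ factors through an oriented $l$-sheeted covering. The degree is therefore divisible by $l$, a contradiction.

In the second case, the limit $g$ is a homeomorphism of $\S^n$ which generates a relatively compact group. Since $g=\id$ on $B(1/2)$, Theorem \ref{thm:Lie} gives $g=\id$ on $\S^n$.
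\end{proof}

Applying the lemma to $g^q$, we obtain
\begin{equation}\label{eq:roots}
|g^q-\id|\leq\delta r\ \text{ on }\tfrac12B\qquad\text{if }0\leq q<T_g(B)/\mu(\delta).
\end{equation}
In particular,
\begin{equation}\label{eq:inward}
T_g(B')\geq T_g(B)/\mu(\eta\lambda)\qquad\text{if $B'\subset\tfrac12B$ has radius at least $\lambda r$.}
\end{equation}
Moreover, a group of $K$-quasiconformal homeomorphisms of $\S^n$ which moves the points of $B(1)$ by at most $\eta$ is trivial. We refer to this as the absence of small subgroups.

\subsection{Almost homomorphisms}
We give each compact abelian Lie group an invariant metric which is flat on the components, and denote the distance from $\gamma$ to the identity by $|\gamma|$. The next lemma is a standard stability result of Hyers--Ulam type.

\begin{lemma}\label{lem:ulam}
Let $G$ be a compact abelian Lie group and $\eps>0$. There is $\delta>0$ with the following property. Let $E$ be an abelian group or a set $\{0,\dots,N\}$, and let $F\colon E\to G$ be such that $F(x+y)$ is within $\delta$ of $F(x)F(y)$ whenever $x,y,x+y\in E$. Then $F$ is within $\eps$ of a homomorphism, respectively of a map $j\mapsto\alpha^j$.
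\end{lemma}

\begin{proof}
The claim is trivial for finite $G$, so it suffices to treat $G=\R/\Z$. Let $c(x,y)\in[-\delta,\delta]$ represent $F(x+y)-F(x)-F(y)$. If $\delta<1/4$, then
\[
c(x,y)+c(x+y,z)=c(x,y+z)+c(y,z).
\]
If $E$ is a group, let $u(x)$ be the value of an invariant mean on $c(x,\cdot)$. Then $F+u$ is a homomorphism.

If $E=\{0,\dots,N\}$ with $N\geq1$, induction gives a real lift $u(j)$ of $F(j)-jF(1)$ with $u(i+j)-u(i)-u(j)=c(i,j)$. Subtract a linear function so that $u(N)=0$, and let $S=\max|u|$. Since $|u(j)+u(N-j)|\leq\delta$, some $j\leq N/2$ has $|u(j)|\geq S-\delta$. Then $S\geq|u(2j)|\geq2S-3\delta$, so $S\leq3\delta$.
\end{proof}

\begin{lemma}\label{lem:embed}
Let $G_i$ and $G$ be compact abelian groups of $K$-quasiconformal homeomorphisms of $\S^n$, with $G_i\to G$ in the Hausdorff distance induced by the uniform metric. Then for large $i$ there are continuous injective homomorphisms $\pi_i\colon G_i\to G$ which move every element by $o(1)$. In particular, $\dim G_i\leq\dim G$. If the dimensions agree, then $\pi_i$ is an isomorphism for large $i$.
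\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:ulam} to nearest point maps $G_i\to G$. The resulting homomorphism $\pi_i$ takes some neighborhood of the identity into a small neighborhood of the identity in a Lie group, and is therefore continuous. Its kernel is a small subgroup, and hence trivial. If the dimensions agree, its image is an open $o(1)$-dense subgroup of $G$.
\end{proof}

\subsection{Weights of torus actions}
We use rational \v{C}ech cohomology. Let $a$ be an effective continuous action of $\T^m=\R^m/\Z^m$ on $\S^n$ with a fixed point, where $m\geq1$. We recall three facts; see \cite{Borel,Hsiang}.
\begin{itemize}
\item The fixed set of a subtorus $S$ has the cohomology of a sphere, whose dimension we denote by $n(S)$.
\item Borel's formula, applied to this fixed set, gives
\begin{equation}\label{eq:borel}
n(S)-n(\T^m)=\sum_{H\supset S}\big(n(H)-n(\T^m)\big).
\end{equation}
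Here $H$ ranges over subtori of codimension one, and all terms are nonnegative.
\item By the localization theorem, the restriction from the equivariant cohomology of a compact $S$-pair to that of its fixed pair becomes an isomorphism once the nonzero elements of $H^*(BS)$ are inverted.
\end{itemize}
Let $W(a)\subset\Z^m$ be the set of primitive characters whose kernel $H$ satisfies $n(H)>n(\T^m)$. We call them the \emph{weights} of $a$.

\begin{lemma}\label{lem:weights}
The set $W(a)$ is finite and spans $\R^m$, and $m\leq n$. If such actions $a_i$ converge uniformly to $a$, then $W(a_i)=W(a)$ for large $i$.
\end{lemma}

\begin{proof}
By \eqref{eq:borel} with $S$ trivial, there are at most $n$ weights up to sign. If a circle $S$ were contained in all of their kernels, then \eqref{eq:borel} would give $n(S)=n$, and $S$ would act trivially. This proves the first statement.

For the second one, it suffices to show that each number $n(S)$ is the same for $a_i$ and $a$ when $i$ is large. Indeed, the weights of $a$ are then weights of $a_i$, and they exhaust the sum in \eqref{eq:borel}. We follow an idea of Floyd \cite{Floyd}.

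Let $F_i$ and $F$ be the fixed sets of $S$ for $a_i$ and $a$, and let $\delta_0>0$ be small. Choose $\delta_0>\delta_1>\dots>\delta_{n+1}>0$ so that the following holds for large $i$, all $x\in F$, and $0\leq l\leq n$: the $a_i(S)$-orbit $X_l$ of the spherical ball $\overline B(x,\delta_{l+1})$ lies in $B(x,\delta_l)$. The inclusions $X_{l+1}\subset X_l$ are then null-homotopic.

Let $CX_l$ be the cone over $X_l$. The Leray spectral sequence for $H_S^*(CX_l,X_l)$ has at most $n$ nonzero rows, and each inclusion induces the zero map on its second page. Hence, each inclusion raises the filtration, and $H_S^*(CX_0,X_0)\to H_S^*(CX_n,X_n)$ vanishes. By localization, so does
\[
\widetilde H^*(F_i\cap X_0)\to\widetilde H^*(F_i\cap X_n).
\]
In degree $-1$, this says that $F_i\cap X_0\neq\emptyset$. As limits of points of $F_i$ lie in $F$, we get $F_i\to F$ in the Hausdorff distance. In the other degrees, it says that the convergence is \emph{regular}: small cycles of $F_i$ bound in small subsets of $F_i$, uniformly for large $i$. By Begle's theorem \cite{Begle}, regularly convergent compact sets eventually have the same homology as their limit.
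\end{proof}

\section{Extension of quasiconformal semiflows}\label{sect:flows}

\begin{defn}
A \emph{$K$-quasiconformal semiflow} consists of a lower semicontinuous function $\tau\colon\R^n\to(0,\infty]$ and a continuous map $(t,x)\mapsto\varphi_t(x)\in\R^n$, defined for $0\leq t<\tau(x)$, such that
\begin{itemize}
\item $\varphi_0=\id$, $\tau(\varphi_tx)=\tau(x)-t$, and $\varphi_{s+t}=\varphi_s\circ\varphi_t$;
\item if $\tau(x)<\infty$, then $\varphi_t(x)\to\infty$ as $t\to\tau(x)$;
\item each $\varphi_t$ is a $K$-quasiconformal embedding of $\{\tau>t\}$.
\end{itemize}
\end{defn}

The following result is related to Zorich's global homeomorphism theorem. It fails in the plane for the flow of $\dot z=e^z$.

\begin{thm}\label{thm:flow}
For a $K$-quasiconformal semiflow on $\R^n$, $n\geq3$, the set $\{\tau<\infty\}$ has measure zero, and each $\varphi_t$ extends to a $K$-quasiconformal homeomorphism of $\S^n$.
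\end{thm}

\subsection{A substitute for the vector field}
The orbits need not be rectifiable. In place of the reciprocal of the speed, we use the Borel function
\[
\rho(x)=\liminf_{s\to0+}\frac{s}{|\varphi_s(x)-x|}\in[0,\infty].
\]
A function $\psi$ is \emph{$L$-slow} at $x$ if $|\psi(\varphi_sx)-\psi(x)|\leq Ls$ for all small $s>0$.

On any given ball, the averages $\Psi^\sigma=\sigma^{-1}\int_0^\sigma\varphi_t\,dt$ are defined for small $\sigma$, and their components are $L_\sigma$-slow for some $L_\sigma$. As $\sigma\to0$, they are bounded in $W^{1,p}$ and tend uniformly to the identity. Hence, the $l\times l$ minors of $D\Psi^\sigma$ converge weakly in $L^{p/l}$ to those of the identity matrix. Recall also that continuous $W^{1,p}$-functions are differentiable almost everywhere, since $p>n$.

\begin{lemma}\label{lem:rho}
The function $\rho$ has the following properties, where $\infty\cdot0=0$.
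\begin{enumerate}
\item If $u$ is Lipschitz, then for almost every $x$ and all $0\leq a<b<\tau(x)$,
\[
\rho(x)\,|u(\varphi_bx)-u(\varphi_ax)|\leq\int_a^b|\nabla(u\circ\varphi_t)(x)|\,dt.
\]
\item If $\psi_1,\dots,\psi_n$ are differentiable and $L$-slow at a point where $\rho<\infty$, then at this point
\[
|d\psi_1\wedge\dots\wedge d\psi_n|\leq L\rho\sum_i\prod_{j\neq i}|\nabla\psi_j|.
\]
\item We have $\rho>0$ almost everywhere.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), it suffices to consider rational $a$ and $b$. The function $w=\int_a^bu\circ\varphi_t\,dt$ is in $W^{1,p}_\loc(\{\tau>b\})$, and $|\nabla w|$ is almost everywhere at most the right hand side. At a point of differentiability, as $s\to0+$,
\begin{align*}
s\,|u(\varphi_bx)-u(\varphi_ax)|+o(s)&=|w(\varphi_sx)-w(x)|\\
&\leq(|\nabla w(x)|+o(1))\,|\varphi_sx-x|.
\end{align*}
This proves (1).

For (2), choose $s_k\to0$ which realize the lower limit $\rho(x)$ and for which the directions of $\varphi_{s_k}x-x$ converge to a unit vector $e$. Then $|\partial_e\psi_i(x)|\leq L\rho(x)$ for every $i$. The claim follows by expanding the determinant in an orthonormal basis containing $e$.

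By (2), the Jacobian of $\Psi^\sigma$ vanishes almost everywhere on $\{\rho=0\}$. These Jacobians converge weakly to $1$, which proves (3).
\end{proof}

\subsection{The counting argument}
Let $Y$ be the closed set $\{\tau\leq1/2\}$. We construct cutoff functions for $Y$ by discarding one set for each dyadic time interval. The decomposition in time is that of Kolmogorov's continuity criterion.

\begin{lemma}\label{lem:cutoff}
Let $V$ be a ball with $\rho\in L^n(V)$, and let $\eps>0$. There is a continuous $v\colon V\to[0,1]$ in $W^{1,p}_\loc(V)$ which is $2$-slow at every point, equals $1$ in a neighborhood of $Y\cap V$, and satisfies
\begin{equation}\label{eq:cutoff}
\int_{\{v>0\}}\rho^n+\int_V(\rho|\nabla v|)^{n/2}\leq C\eps^n.
\end{equation}
\end{lemma}

\begin{proof}
Choose a logarithmic cutoff $u\colon\R^n\to[0,1]$ which is Lipschitz, vanishes near $\overline V$, equals $1$ near infinity, and has $\|\nabla u\|_n\leq\eps$. For $x$ near $\overline V$, put $w_t(x)=u(\varphi_tx)$ if $0\leq t<\tau(x)$, and $w_t(x)=0$ if $t<0$. For $k\geq0$ and real $a<\tau(x)$, let
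\[
A_k(a,x)=2^k\int_{a-2^{-k}}^aw_t(x)\,dt,\qquad\Delta_k=A_k-A_{k-1},
\]
where $A_{-1}=0$. Let $\lambda_k=c2^{-k/12}$, with $c$ chosen so that $\sum_k2\lambda_k=1$. Let $\theta(a)$ equal $1$ for $a\leq1/2$, equal $0$ for $a\geq1$, and be affine in between. We define
\[
v(x)=\sup_{0\leq k\leq k_0,\ a<\tau(x)}\min\Big\{\theta(a),\ \big(\Delta_k(a,x)/\lambda_k-1\big)_+\Big\},
\]
where $k_0$ is chosen next. Since $\Delta_k(a,\varphi_sx)=\Delta_k(a+s,x)$ for small $s$, the function $v$ is $2$-slow.

Every point of $\overline V$ has a neighborhood $O$ and a time $b<\inf_O\tau$ such that either $b=1$, or $w_t=1$ on $O$ for all $t$ close to $b$. We cover $\overline V$ by finitely many such sets, and take $k_0$ so large that $A_{k_0}(b,\cdot)=1$ on those of the second kind. At each point of such a set, $\Delta_k(b,x)\geq2\lambda_k$ for some $k\leq k_0$, so the term with $a=b$ equals $\theta(b)$. It follows that $v=1$ near $Y\cap V$.

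It also follows that on each $O$, of either kind, the supremum may be restricted to $0\leq a\leq b$. Thus, $v$ is continuous, and it is locally a supremum over rational $a$. The gradients of the functions in this supremum have the common majorant $C(k_0)\int_0^b|\nabla w_t|\,dt\in L^p_\loc(O)$. Hence, $v\in W^{1,p}_\loc(V)$, and $|\nabla v|$ is at most the supremum of the norms of these gradients.

For each of the $2^k$ dyadic intervals $I\subset[0,1]$ of length $2^{-k}$, let $I^*$ be the interval of length $3\cdot2^{-k}$ with the same right endpoint, and put
\[
E_I(x)=\int_{I^*\cap[0,\tau(x))}|\nabla w_t(x)|\,dt.
\]
By quasiconformality, $\int_{\{\tau>t\}}|\nabla(u\circ\varphi_t)|^n\leq K\eps^n$. Minkowski's inequality therefore gives $\|E_I\|_n\leq C2^{-k}\eps$.

If $a\in I$, then $|\Delta_k(a,x)|$ is at most the oscillation of $t\mapsto w_t(x)$ on $[a-2^{1-k},a]\subset I^*$. By Lemma \ref{lem:rho}(1) and the definition of $\Delta_k$, almost everywhere in $V\cap\{\tau>a\}$ we have
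\[
\rho\,|\Delta_k(a,\cdot)|\leq E_I,\qquad|\nabla\Delta_k(a,\cdot)|\leq2^{k+1}E_I.
\]
The pair $(k,a)$ contributes to $v$ and $\nabla v$ only where $\Delta_k>\lambda_k$, and there $\rho\leq E_I/\lambda_k$. Consequently,
\[
\rho\,\chi_{\{v>0\}}\leq\max_{k,I}\frac{E_I}{\lambda_k},\qquad
\rho\,|\nabla v|\leq\max_{k,I}\frac{2^{k+1}E_I^2}{\lambda_k^2}.
\]
The left hand side of \eqref{eq:cutoff} is thus at most
\[
C\sum_k2^k\,2^{kn/2}\lambda_k^{-n}(2^{-k}\eps)^n=C\eps^n\sum_k2^{k(1-5n/12)}.
\]
The series converges since $n\geq3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flow}]
By rescaling time, it suffices to treat $Y$ and $\varphi_{1/2}$. No point of $Y$ is stationary. Hence, Lemma \ref{lem:rho}(1), applied to a coordinate function, shows that $\rho\in L^n(V)$ for all small balls $V$ around a point of $Y$. Let $v_i$ be given by Lemma \ref{lem:cutoff} with $\eps=2^{-i}$. Since $\rho>0$ almost everywhere, the Borel--Cantelli lemma gives $v_i\to0$ almost everywhere. Thus, $Y$ has measure zero.

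Fix $z\notin Y$, and let $\iota$ be a sense-preserving M\"obius map taking $\varphi_{1/2}(z)$ to $\infty$. We may assume that $z\notin\overline V$. By injectivity, $\iota\circ\varphi_{1/2}$ is bounded on $V\setminus Y$, and hence its derivative is in $L^n(V\setminus Y)$. Let $F$ be one of its components, let $\zeta\in C_c^\infty(V)$, and let $\omega$ be the wedge product of the differentials of $n-1$ components of $\Psi^\sigma$. Since $(1-v_i)\zeta F$ has compact support in $V\setminus Y$,
\[
\int_{V\setminus Y}(1-v_i)\,d(\zeta F)\wedge\omega=\int_V\zeta F\,dv_i\wedge\omega.
\]
By Lemma \ref{lem:rho}(2) and H\"older's inequality, the right hand side is bounded, up to a factor independent of $i$, by
\[
\|\rho\chi_{\{v_i>0\}}\|_n\|D\Psi^\sigma\|_n^{n-1}+\|\rho\nabla v_i\|_{n/2}\|D\Psi^\sigma\|_n^{n-2}.
\]
This tends to zero as $i\to\infty$. Hence, $\int_{V\setminus Y}d(\zeta F)\wedge\omega=0$. Letting $\sigma\to0$, we get $\int_{V\setminus Y}\partial_j(\zeta F)=0$ for every $j$. That is, $F\in W^{1,n}(V)$.

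By Reshetnyak's theorems, $\varphi_{1/2}$ now extends to a continuous and open quasiregular map $\R^n\to\S^n$. The extension is injective. Otherwise, two disjoint open sets would have images which overlap in an open set, and this set would lie in the image of $Y$, which has measure zero. Finally, the isolated point $\infty$ is removable, and the dilatation bounds hold almost everywhere.
\end{proof}

\section{Comparison of escape times}\label{sect:harnack}

By a \emph{flow} we mean a continuous one-parameter group $(\Phi_t)_{t\in\R}$ of $K$-quasiconformal homeomorphisms of $\S^n$. Let $g_k$ be embeddings and let $t_k\to\infty$. We say that $(g_k,t_k)$ \emph{follows} $\Phi$ if the following holds. Whenever $J\ni0$ is a compact interval and $\Phi_t(x)\neq\infty$ for all $t\in J$, there is a neighborhood of $x$ on which the maps $g_k^j$ with $j/t_k\in J$ are defined for large $k$, and $g_k^j-\Phi_{j/t_k}\to0$ there, uniformly in the point and in $j$.

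\begin{prop}\label{prop:follow}
Let $g_k$ be uniformly $K$-quasiconformal, let $t_k\to\infty$, and suppose that $\liminf_kT_{g_k}(B(R))/t_k>0$ for every integer $R\geq1$. Then a subsequence of $(g_k,t_k)$ follows a flow $\Phi$ for which the orbit of $\infty$ has measure zero.
\end{prop}

\begin{proof}
Put $\varphi^k_t=g_k^{\lfloor tt_k\rfloor}$. For each $R$ there is $c_R>0$ such that these maps are bounded on $[0,c_R]\times B(R)$ for large $k$. On $[0,c_R]\times B(R/4)$ they are equicontinuous in $x$, and by \eqref{eq:roots} asymptotically equicontinuous in $t$. We pass to a subsequence which converges uniformly on all of these sets. By \eqref{eq:roots}, also $g_k\to\id$ locally uniformly.

Let $\tau(x)$ be the supremum of those $t$ for which $\varphi^k$ converges uniformly to a continuous limit $\varphi$ on $[0,t]\times O$, for some neighborhood $O$ of $x$. This function is lower semicontinuous and positive. Composition gives $\tau(x)\geq t+\tau(\varphi_tx)$ for $t<\tau(x)$, as well as the semigroup law. As $\tau$ has a positive lower bound on compact sets, an orbit with $\tau<\infty$ tends to $\infty$. This in turn forces $\tau(x)=t+\tau(\varphi_tx)$.

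Each $\varphi_t$ is locally a finite composition of short-time maps, and hence open. Being a limit of $K$-quasiconformal embeddings, it is one itself. Thus, Theorem \ref{thm:flow} gives extensions $\Phi_t$. They satisfy the semigroup law, and by equicontinuity $\Phi_t\to\id$ as $t\to0$. Together with their inverses they form a flow, and $\tau(x)$ is the first time at which $\Phi_t(x)=\infty$.

This proves the required convergence for positive times. For negative times it follows by taking inverses. Finally, the orbit of $\infty$ is covered by countably many quasiconformal images of the null set $\{\tau<\infty\}\cup\{\infty\}$.
\end{proof}

We now prove a converse to \eqref{eq:inward}. The selection of balls in the proof is a variant of Zalcman's rescaling argument.

\begin{thm}\label{thm:harnack}
There are $C_0\geq1$ and $R_0\geq4$ such that $T_g(B)\leq C_0T_g(4B)$ whenever $g\colon U\to\R^n$ is uniformly $K$-quasiconformal and $R_0B\subset U$.
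\end{thm}

\begin{proof}
Let $C_0=\mu(\eta)+1$, $\mu_1=\mu(\eta/8)$, and $c_R=(C_0\mu_1)^{-2R-1}$. We write $T=T_g$, and call a ball $B$ \emph{bad} if $T(B)>C_0T(4B)$.

Let $B$ be bad with radius $r$, put $t=T(4B)$, and suppose that $T(RB)<c_Rt$ for an integer $R\geq1$. We claim that there is a bad ball $B'$ of radius $r/2$, centered in $RB$, with $T(4B')<t$.

To see this, choose balls $B_0=\frac12B,B_1,\dots,B_{2R}$ of radius $r/2$, centered in $RB$, with $B_{i+1}\subset2B_i$. We center the last one at a point which realizes $T(RB)$, so that $T(B_{2R})\leq T(RB)$. By \eqref{eq:inward}, $T(B_0)\geq t/\mu_1$. If no $B_i$ is as claimed, then
\[
T(B_{i+1})\geq T(4B_i)/\mu_1\geq\min\{t,T(B_i)/C_0\}/\mu_1.
\]
This gives $T(B_{2R})\geq c_Rt$, a contradiction.

Suppose now that the theorem is false. Then for each $k$ there are $g_k$ and a bad ball $B$ with $4kB$ in the domain of $g_k$. We replace $B$ by $B'$ as long as the claim applies with some $R\leq k$. The process stops since $T(4B)$ decreases, and the center moves by at most $2kr$ in total. After conjugating by a similarity, $g_k$ is defined on $B(k)$, and $t_k=T_{g_k}(B(4))$ satisfies
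\[
T_{g_k}(B(1))>C_0t_k,\qquad T_{g_k}(B(R))\geq c_Rt_k\quad(R=1,\dots,k).
\]

We pass to a subsequence. If $t_k$ is constant, then $g_k$ converges to a homeomorphism $g$ of $\R^n$, and we put $\gamma=g^{t_k}$. If $t_k\to\infty$, we put $\gamma=\Phi_1$, where $\Phi$ is given by Proposition \ref{prop:follow}. In the latter case, the orbits of $\overline B(4)$ stay bounded up to time $1$, and those of $B(1)$ up to time $C_0$.

In both cases, $\gamma$ is a homeomorphism of $\S^n$ with $K$-quasiconformal iterates, $T_\gamma(B(1))>\mu(\eta)$, and $g_k^{t_k}\to\gamma$ uniformly on $B(4)$. By Lemma \ref{lem:newman}, $|\gamma-\id|\leq\eta$ on $B(5)$. For large $k$, this contradicts the definition of $t_k$.
\end{proof}

Together with \eqref{eq:inward}, the theorem gives
\begin{equation}\label{eq:chain}
T_g(B')\geq T_g(B)/(C_0\mu_1)
\end{equation}
whenever $R_0B\subset U$ and $B'\subset2B$ has at least half the radius of $B$.

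\begin{cor}\label{cor:loss}
There is $\beta>0$, and for every $S\geq1$ a constant $C_S$, with the following property. If $g$ is uniformly $K$-quasiconformal and defined on $B(s)$, where $1\leq s\leq S$, then $g^4$ is defined at all $x$ with $|x|<s-C_ST_g(B(1/4))^{-\beta}$.
\end{cor}

\begin{proof}
Put $B_y=B(y,(s-|y|)/R_0)$. By \eqref{eq:inward} and boundedly many uses of \eqref{eq:chain}, we have $T_g(B_0)\geq c_ST_g(B(1/4))$. We then move along the segment from $0$ to $x$, with each step at most the radius of the current ball $B_y$. This takes at most $1+R_0\log(s/(s-|x|))$ uses of \eqref{eq:chain}. Hence,
\[
T_g(B_x)\geq c_S'(s-|x|)^{1/\beta}\,T_g(B(1/4))
\]
for a suitable $\beta$. If the right hand side is at least $5$, then $g^4(x)$ is defined.
\end{proof}

\section{Limit groups at a neutral fixed point}\label{sect:limits}

In this section and the next, $h$ is a uniformly $K$-quasiconformal embedding of a bounded neighborhood of $0$. We assume that $0$ is a neutral fixed point of $h$ which is not a Siegel point.

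\subsection{Notation and first estimates}
If $j\in\Z$ and $h^j$ is defined on $B(2|x|)$, then
\begin{equation}\label{eq:neutral}
|x|/\Lambda\leq|h^j(x)|\leq\Lambda|x|.
\end{equation}
Indeed, otherwise \eqref{eq:qs} shows that one of the maps $g=h^{\pm j}$ takes the closure of $B=B(|x|)$ into $B$. The rings $g^i(B\setminus g(\overline B))$ are then nested, with moduli bounded below. Hence, $g^i(B)$ shrinks to $0$, and $0$ is attracting or repelling.

Let $N(r)$ be the supremum of those $j\geq0$ for which $h^j$ is defined on $B(r)$, and let $A=2\Lambda$. Clearly $N(r)\to\infty$ as $r\to0$. By \eqref{eq:neutral}, if $h^j$ is defined on $B(r)$, then both $h^{-j}$ and $h^{2j}$ are defined on $B(r/A)$. In particular,
\begin{equation}\label{eq:double}
N(r/A)\geq2N(r).
\end{equation}
Moreover, $N(r)<\infty$ for every $r$. Otherwise, the sets $\bigcup_{j\in\Z}h^j(B(s))\subset B(\Lambda s)$ with $s$ small would make $0$ a Siegel point.

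Write $h_r(x)=h(rx)/r$. For two partially defined maps, let $d(g,g')$ be the infimum of $1$ and of all $\eps$ such that both maps are defined on $B(1/\eps)$ and differ there by at most $\eps$. This satisfies the triangle inequality. Let $\cQ$ be the compact set of $K$-quasiconformal homeomorphisms $\gamma$ of $\R^n$ with $|x|/\Lambda\leq|\gamma(x)|\leq\Lambda|x|$. On $\cQ$, the metric $d$ gives the topology of uniform convergence on $\S^n$.

Let $r_k\to0$, and abbreviate $h_k=h_{r_k}$. A sequence of integers $(j_k)$ is \emph{admissible} if, for every $R$, we have $|j_k|\leq N(Rr_k)$ for large $k$. Equivalently, $h_k^{j_k}$ is eventually defined on every ball. Such a sequence of maps subconverges to an element of $\cQ$.

The functions $\gamma\mapsto\inf_jd(\gamma,h_k^j)$ are $1$-Lipschitz on $\cQ$, so they converge uniformly after we pass to a subsequence. We call the zero set $G$ of their limit the \emph{limit group} of $(r_k)$. Thus, every element of $G$ is the limit of $h_k^{j_k}$ for an admissible $(j_k)$, and every subsequential limit of this form lies in $G$. Sums and negatives of admissible sequences are admissible. Hence, $G$ is a compact abelian group, and by Theorem \ref{thm:Lie} a Lie group.

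Replacing $r_k$ by $s_kr_k$, where $s_k\to s\in(0,\infty)$, conjugates $G$ by a dilation. By a diagonal choice of scales, a Hausdorff limit of limit groups is contained in a limit group.

\subsection{Absence of small divisors}
We fix a sequence $(r_k)$ with limit group $G$. The next lemma says that the iterates cannot stay close to $G$ for as long as they are defined. If they did, we could double their number repeatedly with a summable loss of domain.

\begin{lemma}\label{lem:divisors}
For every $R\geq2$, there are $0\leq j_k\leq N(Rr_k)$ such that a subsequence of $h_k^{j_k}$ converges on $B(R)$ to an embedding which does not agree on $B(1/2)$ with any element of $G$.
\end{lemma}

\begin{proof}
Suppose not, and put $N_k=N(Rr_k)$ and $L_k=N(2Rr_k)$. By normality, every $h_k^j$ with $0\leq j\leq N_k$ is within $o(1)$ of an element of $G$ on $B(1/2)$, uniformly in $j$. By Theorem \ref{thm:Lie} and compactness, elements of $G$ which are close on a fixed ball are close in $G$. Hence, Lemma \ref{lem:ulam} gives $\alpha=\alpha_k\in G$ with
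\begin{equation}\label{eq:model}
\max_{0\leq j\leq N_k}\ \sup_{B(1/2)}|h_k^j-\alpha^j|\to0.
\end{equation}

Let $L$ range over the numbers $2^iL_k\leq N_k$ with $i\geq0$, and put
\[
e(L)=L\min_{1\leq q\leq L}|\alpha^q|/q.
\]
Let $q(L)$ be the largest multiple of a minimizer which does not exceed $L$. Then $L/2<q(L)\leq L$ and $|\alpha^{q(L)}|\leq e(L)$.

We count the $L$ with $\delta<e(L)\leq2\delta$. If $L'\leq L/4$ are two of them, then $q=q(L)-q(L')$ lies in $(L/4,L]$, so $|\alpha^q|>\delta/4$. Thus, after we omit every second such $L$, the points $\alpha^{q(L)}$ are $\delta/4$-separated in a ball of radius $2\delta$. Their number is bounded in terms of $G$ alone. Since $e(L)\leq\operatorname{diam}G$, it follows that
\begin{equation}\label{eq:sum}
\sum_L\big(e(L)+L/N_k\big)^{\beta/2}\leq C,
\end{equation}
with $C$ independent of $k$.

By \eqref{eq:double}, admissible sequences are $o(L_k)$. Hence, by \eqref{eq:model}, the set $\{\alpha^j:|j|\leq L_k/8\}$ is $o(1)$-dense in $G$. So is each of its translates. Therefore, each interval $[L/2,L]$ contains a $q$ with $|\alpha^q|=o(1)$, and $\max_Le(L)\to0$.

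Let $\nu(L)$ be the reciprocal of the escape time of $h_k^{q(L)}$ from $B(1/4)$. By the above, $h_k^{q(L)}\to\id$ on $B(1/2)$ uniformly in $L$, so $\max_L\nu(L)\to0$. Moreover, \eqref{eq:model} shows that $h_k^{iq(L)}$ moves the points of $B(1/4)$ by at most $\eta/4$ as long as $iL\leq N_k$ and $ie(L)\leq c$, where $c=c(G)>0$. Thus, $\nu(L)\leq C(e(L)+L/N_k)$. With \eqref{eq:sum}, this gives
\[
\sum_L\nu(L)^\beta\leq C\max_L\nu(L)^{\beta/2}\to0.
\]

The map $h_k^{L_k}$ is defined on $B(2R)$. Suppose that $h_k^L$ is defined on $B(s)$, where $R\leq s\leq2R$. Since $4q(L)>2L$, Corollary \ref{cor:loss} applied to $h_k^{q(L)}$ shows that $h_k^{2L}$ is defined on $B(s-C_{2R}\nu(L)^\beta)$. For large $k$, the total loss of radius is less than $R$. We thus reach an iterate of order greater than $N_k$ which is defined on $B(R)$. This contradicts the definition of $N_k$.
\end{proof}

\begin{prop}\label{prop:transversal}
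After passing to a subsequence, there are admissible $q_k>0$ and $t_k\to\infty$ such that $(h_k^{q_k},t_k)$ follows a flow $\Phi$. This flow fixes $0$, commutes with $G$, and does not fix $\infty$. The orbit of $\infty$ has measure zero.
\end{prop}

\begin{proof}
For each integer $R\geq2$, let $\gamma_R\colon B(R)\to\R^n$ be the limit in Lemma \ref{lem:divisors}. The maps $\kappa\circ\gamma_R$, $\kappa\in G$, are limits of iterates of $h_k$, and hence uniformly $K$-quasiconformal. Their escape times from $B(1)$ are bounded. Otherwise, Lemma \ref{lem:newman} and the compactness of $G$ would make one of them the identity on $B(1/2)$.

Let $g_R=\kappa\circ\gamma_R$ have the largest escape time from $B(1)$, and denote this time by $t_R$. Every subsequential limit of $(\gamma_R)$ lies in $G$, so $t_R\to\infty$. By \eqref{eq:chain} and Proposition \ref{prop:follow}, a subsequence of $(g_R,t_R)$ follows a flow $\Phi$ for which the orbit of $\infty$ has measure zero. Since $g_R$ fixes $0$ and commutes with $G$ on $B(R/A)$, the flow fixes $0$ and commutes with $G$.

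For each $R$, choose an iterate $h_k^q$, with $k=k(R)$ increasing, which is very close to $g_R$. Specifically, we require that it be defined on $B(R/2)$, and that its orbits stay within $1/R$ of those of $g_R$ for $Rt_R$ steps in either direction, as long as the latter remain in $B(R/(2A))$. The exponents $q$ are then admissible, and these iterates follow $\Phi$ with the same times $t_R$.

Suppose that $\Phi$ fixes $\infty$. Then each $\Phi_t$ is a locally uniform limit on $\R^n$ of iterates of $h_k$, so $\Phi_t\in G$. The maps
\[
(\Phi_{-1/t_R}\circ g_R)^j=\Phi_{-j/t_R}\circ g_R^j,\qquad0\leq j\leq t_R,
\]
tend uniformly to the identity on $B(1)$. This contradicts the maximality of $t_R$. Finally, by passing to a subsequence and reversing time if needed, we make the exponents positive.
\end{proof}

\section{Dimension of the limit groups}\label{sect:dimension}

The flow of Proposition \ref{prop:transversal} could still be a rotation, which would enlarge the limit group at smaller scales. To exclude this, we show that the dimension cannot be lost again. Rescaling arguments of this kind were used by Pan \cite{Pan} for isometric actions on tangent cones. Here the required rigidity comes from Lemma \ref{lem:weights}.

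\begin{prop}\label{prop:dimension}
All limit groups of $h$ have the same dimension.
\end{prop}

\begin{proof}
Let $m\leq n$ be the largest dimension of a limit group. We may assume that $m\geq1$. Let $\cT$ be the set of limit groups of dimension $m$.

\emph{Step 1: Reduction to tori.} Suppose that $G_i\in\cT$ converge to $G$. Then $G$ lies in a limit group, so $\dim G\leq m$. By Lemma \ref{lem:embed}, $G_i\cong G$ for large $i$. Hence, the groups in $\cT$ have boundedly many components. Replacing $h$ by $h^b$ replaces each limit group $G$ by $\{\gamma^b:\gamma\in G\}$, which has the same dimension. We may thus assume that all groups in $\cT$ are tori. Then no limit group properly contains an $m$-torus, and $\cT$ is compact.

\emph{Step 2: A compact family of actions.} Let $\cA$ be the set of isomorphisms from $\T^m$ onto members of $\cT$, with the uniform distance. Fix $a_0\in\cA$, and let
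\[
\cA_0=\{a\in\cA:W(a)=W(a_0)\}.
\]
This set is invariant under conjugation by dilations.

It is also compact. Indeed, let $a_i\in\cA_0$. By Step 1 and Lemma \ref{lem:embed}, along a subsequence $a_i=a_i'\circ P_i$, where $a_i'\to a\in\cA$ and $P_i\in GL_m(\Z)$. By Lemma \ref{lem:weights}, the transpose of $P_i$ maps $W(a)$ onto $W(a_0)$ for large $i$. These sets are finite and spanning, so only finitely many $P_i$ occur, and $(a_i)$ subconverges in $\cA_0$. By compactness and Lemma \ref{lem:weights}, every member of $\cA$ which is sufficiently close to $\cA_0$ belongs to $\cA_0$.

\emph{Step 3: Rotation vectors.} For each $\delta>0$ there is $R$ with the following property: if $(r_k)$ has limit group $G\in\cT$, then for large $k$ all $h_k^j$ with $|j|\leq N(Rr_k)$ are within $\delta$ of $G$. Otherwise, a diagonal choice of scales with $R\to\infty$ would give a limit group which properly contains a member of $\cT$.

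We now fix $\eps>0$, sufficiently small in terms of $\cA_0$, $n$ and $K$. By the preceding paragraph, Lemma \ref{lem:ulam}, and the compactness of $\cA_0$, we may fix $R$ so that the following holds. If the limit group of $(r_k)$ is the image of $a\in\cA_0$, then for large $k$ and $r=r_k$ there is $\alpha\in\T^m$ with
\begin{equation}\label{eq:rotation}
d\big(h_r^j,a(j\alpha)\big)\leq\eps\qquad\text{for all }|j|\leq N(Rr).
\end{equation}
We call any pair $(r,\alpha)$ which satisfies \eqref{eq:rotation} for some $a\in\cA_0$ a \emph{model}. It is \emph{$\theta$-dense} if $\{j\alpha:|j|\leq N(r/\theta)\}$ is $\theta$-dense in $\T^m$. We use the maximum metric on $\T^m$.

Consider models $(r_k,\alpha_k)$ with $r_k\to0$. Pass to a subsequence which has a limit group $G$, and along which the actions converge to some $a\in\cA_0$. As in the definition of limit groups, we may assume that the limits of $(h_k^{j_k},j_k\alpha_k)$, with $(j_k)$ admissible, include all subsequential limits and form a closed subgroup $\Gamma$ of $G\times\T^m$. It projects onto $G$, and $d(\gamma,a(t))\leq\eps$ for all $(\gamma,t)\in\Gamma$.

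The kernels of both projections of $\Gamma$ are small subgroups, and hence trivial. So $\Gamma$ is the graph of an isomorphism $a'$ from a closed subgroup of $\T^m$ onto $G$, and $a'$ is within $\eps$ of $a$. This has two consequences.
\begin{enumerate}
\item[(i)] If the models are $\theta_k$-dense with $\theta_k\to0$, then $a'$ is defined on all of $\T^m$. Hence, $G\in\cT$, and $a'\in\cA_0$ by Step 2.
\item[(ii)] If $G\in\cT$, then $a'$ is again defined on all of $\T^m$. Hence, for each $\theta>0$ the models are eventually $\theta$-dense.
\end{enumerate}

\emph{Step 4: Passing to a smaller scale.} We claim that there is $\theta_0>0$ with the following property. If $(r,\alpha)$ is a $\theta_0$-dense model with $r<\theta_0$, then there is a model $(r/A,\alpha')$ with $|\alpha'-\alpha|\leq1/N(Rr)$.

If not, take counterexamples $(r_k,\alpha_k)$ for $\theta_0=1/k$, and let $a'\in\cA_0$ be given by (i). The limit group of $(r_k/A)$ is the image of the action $a''\in\cA_0$ defined by $a''(t)(x)=A\,a'(t)(x/A)$. By Step 3, for large $k$ there are models $(r_k/A,\alpha_k')$ with action $a''$. For $|j|\leq N(Rr_k)$ we have $d(h_k^j,a'(j\alpha_k))\leq3\eps$, and therefore
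\[
d\big(a''(j\alpha_k),a''(j\alpha'_k)\big)\leq(3A+1)\eps.
\]
As $\cA_0$ is compact and $\eps$ is small, $|j(\alpha_k'-\alpha_k)|\leq1/10$ for all these $j$. This implies $|\alpha_k'-\alpha_k|\leq1/N(Rr_k)$, a contradiction.

\emph{Step 5: Iteration.} Let $0<\theta\leq\theta_0$. By \eqref{eq:double}, there is $\theta'\leq\theta/2$ such that $N(r/\theta')\leq\theta N(Rr)/4$ for all $r$. By (ii), applied to scales whose limit group is the image of $a_0$, there is a $\theta'$-dense model $(r,\alpha_0)$ with $r<\theta_0$ and $N(Rr)\geq1$.

We apply Step 4 repeatedly to obtain models $(A^{-i}r,\alpha_i)$. By \eqref{eq:double}, they satisfy $|\alpha_i-\alpha_0|\leq2/N(Rr)$. Hence, $|j\alpha_i-j\alpha_0|\leq\theta/2$ for $|j|\leq N(r/\theta')$. All of these models are therefore $\theta$-dense, and the process never stops.

Thus, for every $\theta>0$, each sufficiently small scale is within a factor $A$ of the scale of a $\theta$-dense model. By (i), every limit group is conjugate by a dilation to a member of $\cT$.
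\end{proof}

\begin{cor}\label{cor:parabolic}
The flow of Proposition \ref{prop:transversal} satisfies $\Phi_t(x)\to0$ as $t\to\pm\infty$, for every $x\in\S^n$.
\end{cor}

\begin{proof}
Suppose first that $\Phi$ is relatively compact. Then $\Phi$ and $G$ generate a compact abelian Lie group $G'$. Its identity component does not fix $\infty$, so $\dim G'>\dim G$. The $G'$-orbit of a small ball around $0$ is bounded. On this ball, every element of $G'$ is therefore a limit of iterates of $h_k$, and it satisfies \eqref{eq:neutral} on a fixed smaller ball.

Consequently, as $s\to0$, the groups $\{s^{-1}\gamma(s\,\cdot):\gamma\in G'\}$ subconverge to a group in $\cQ$. By a diagonal choice of scales, this group lies in a limit group. By Lemma \ref{lem:embed}, its dimension exceeds $\dim G$, contrary to Proposition \ref{prop:dimension}.

The closure of the group generated by $\Phi_1$ is thus locally compact but not compact. By Weil's lemma on monothetic groups, it is discrete. An element of infinite order in a discrete quasiconformal group is parabolic or loxodromic \cite{GM}. That is, its fixed set is $\{x_+,x_-\}$, where possibly $x_+=x_-$, and its iterates tend to $x_\pm$ locally uniformly outside $x_\mp$ as the exponent tends to $\pm\infty$.

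If $x_+\neq x_-$, then the flow shrinks a ball around $0$ to a point in one time direction, without meeting $\infty$. This contradicts \eqref{eq:neutral}. Hence, $x_+=x_-=0$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sect:main}

A fixed point in the branch set of a uniformly quasiregular map is attracting \cite{HMM}. Hence, $f$ is injective near the neutral fixed point $x_0$. In a smooth chart, it becomes a uniformly $K$-quasiconformal embedding $h$ fixing $0$, for a suitable $K$.

A Siegel point lies in the Fatou set, so the two cases exclude each other. Suppose that $0$ is not a Siegel point. Then $N(r)<\infty$ for all $r$, so the iterates are not equicontinuous at $x_0$, and $x_0$ lies in the Julia set. The remaining claims rest on the following lemma.

\begin{lemma}\label{lem:petal}
There is $\theta\in(0,1)$ with the following property. Let $x,h(x),\dots,h^j(x)=y$ be an orbit segment on which $y$ has the smallest norm, and suppose that $0<|y|<\theta\min\{1,|x|\}$. Then the forward orbit of $y$ enters $B(|y|/2)$, and stays in $B(|y|/\theta)$ until it does.
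\end{lemma}

\begin{proof}
Suppose that $x_k,y_k$ are counterexamples for $\theta=1/k$, and let $r_k=|y_k|$. Pass to a subsequence for which $y_k/r_k\to y$ and Proposition \ref{prop:transversal} applies. Since $(q_k)$ is admissible, \eqref{eq:neutral} shows that on bounded sets the intermediate iterates $h_k^i$, $|i|\leq q_k$, change norms by a factor of at most $\Lambda$.

Suppose that the backward $\Phi$-orbit of $y$ avoids $\infty$. It tends to $0$ by Corollary \ref{cor:parabolic}. Hence, the backward $h_k$-orbit of $y_k/r_k$ stays in a fixed ball until it enters $B(1/2)$. This is impossible, since that orbit reaches $x_k/r_k\to\infty$ without entering $B(1)$.

Thus, $y=\Phi_t(\infty)$ for some $t>0$. By Corollary \ref{cor:parabolic}, the orbit of $\infty$ is not periodic. So the forward $\Phi$-orbit of $y$ avoids $\infty$, and it tends to $0$. It follows that the forward $h_k$-orbit of $y_k/r_k$ enters $B(1/2)$, and stays in a fixed ball until it does. This contradicts the choice of $y_k$.
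\end{proof}

Let $P$ be the open set of those $x$ for which $|h^j(x)|<\theta\min\{1,|x|\}$ for some $j\geq1$. For $x\in P$, Lemma \ref{lem:petal} applies to the first such point $y=h^j(x)$. It then applies to the first point of the orbit in $B(|y|/2)$, and so on. Hence, the whole forward orbit is defined and tends to $0$. The iterates are bounded on $P$, so the convergence is locally uniform.

To compute the density, let $r_k\to0$, and pass to a subsequence as in Proposition \ref{prop:transversal}. If $x\neq0$ is not on the $\Phi$-orbit of $\infty$, then Corollary \ref{cor:parabolic} gives $r_kx\in P$ for large $k$. That orbit has measure zero. By dominated convergence, the density of $P$ in $B(r_k)$ tends to $1$. Since $(r_k)$ was arbitrary, $P$ has density one at $0$. The same argument applies to $h^{-1}$.

Finally, suppose that $x_k\to0$ are nonzero fixed points of $h$. Taking $r_k=|x_k|$, we obtain a fixed point of $\Phi$ on the unit sphere, contrary to Corollary \ref{cor:parabolic}. This completes the proof. \qed

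\section{Proof of Theorem \ref{thm:fatou}}\label{sect:fatou}

No forward orbit other than the fixed one stays forever in a small neighborhood of a repelling fixed point. Hence, by Theorem \ref{thm:main}, the fixed points in the Julia set are exactly the repelling and parabolic ones, and they are isolated. They form a compact set, so there are finitely many.

Let $U$ be a Fatou component with $f(U)\subset U$. Suppose first that $f^{j_k}\to\gamma$ in $U$, where $j_k\to\infty$ and $\gamma$ is non-constant. We may assume that $l_k=j_{k+1}-j_k\to\infty$ and $f^{l_k}\to\gamma'$. Non-constant limits map $U$ into $U$. Hence, $\gamma'\circ\gamma=\gamma$, so $\gamma'=\id$ on the open set $\gamma(U)$. In particular, $\gamma'$ is non-constant, and also $\gamma\circ\gamma'=\gamma$. The last identity shows that $\{\gamma'=\id\}$ is open and closed in the complement of the branch set of $\gamma$. This complement is connected and dense in $U$ \cite{Rickman}. Thus, $\gamma'=\id$, and $U$ is a rotation domain.

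Otherwise, all limits are constant. They are fixed points, and the distance between $f^j(x)$ and $f^{j+1}(x)$ tends to zero for $x\in U$. The set of limits is therefore connected.

Suppose that a limit $x_0$ lies in $U$. It is then attracting or a Siegel point, and the latter is incompatible with a constant limit. So $f^j\to x_0$ near $x_0$, and hence in all of $U$.

In the remaining case, the limits form a connected subset of the finite set of fixed points in the Julia set. Hence, $(f^j)$ converges in $U$ to a single point $x_0\in\partial U$. Orbits in $U$ tend to $x_0$ without reaching it, so $x_0$ is not repelling. It is therefore parabolic. \qed

\end{document}
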